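# A PTAS for Shortest Paths under Every Symmetric Norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** The minimum-norm path problem asks for an $s$–$t$ path whose vector of edge values is smallest in a given monotone symmetric norm. The best known polynomial-time approximation ratio was $O(\log\log m)$ on graphs with $m$ edges, and the existence of a constant-factor approximation was open. We give a deterministic PTAS, and we show that there is no FPTAS unless P = NP.

The main ingredient is an algorithm for shortest paths with $k$ budgets that exceeds each budget by a factor of at most $1+\varepsilon$ and runs in time $(1/\varepsilon)^{O(k)}$ times a fixed polynomial. It extends to general additive dynamic programs. It also improves the ratio for minimum-norm bipartite perfect matching from $O(\log m)$ to $O(\log\log m)$.

## 1. Introduction

Let $U$ be a set of $m$ elements with rational values $v_e\ge0$, and let $\mathcal F$ be a family of nonempty feasible subsets. For $S\subseteq U$, let $v[S]\in\mathbb R^U$ agree with $v$ on $S$ and vanish elsewhere. A norm $f$ is *monotone symmetric* if it is invariant under permutations of the coordinates and $0\le x\le y$ implies $f(x)\le f(y)$. The *minimum-norm problem* is to minimize $f(v[S])$ over $S\in\mathcal F$, given an oracle for $f$.

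### 1.1 Previous results

Chakrabarty and Swamy [4] initiated the study of general norm objectives, for load balancing and clustering. Chen, Li, Rabani and Zhang [5] introduced the formulation above and proved the best previous bounds for paths and matchings.

* For **$s$–$t$ paths**, they obtain an $\alpha$-approximation in time $m^{O(\log\log m/\alpha)}$ for $9\le\alpha\le\log\log m$. In polynomial time this gives the ratio $O(\log\log m)$. They show that the natural LP has a large integrality gap, and they leave open whether a constant ratio is achievable in polynomial time.
* For **perfect matchings**, their general reduction gives the ratio $O(\log m)$. They obtain the ratio $8+\delta$ if a small constant fraction of the vertices may stay unmatched.

The recent algorithms for norm-budgeted packing [1] concern downward-closed families, so they do not cover these problems.

The obstacle is the classical shortest path problem with $k$ budgets. Its approximation schemes [8, 13, 14, 15] take time $(m/\varepsilon)^{O(k)}$. Standard rounding applied to a balanced recursion improves this to $(\log m/\varepsilon)^{O(k)}\operatorname{poly}(m)$. Symmetric norms lead to $k=\Theta(\log m)$, where this bound is still $m^{O(\log\log m)}$. For unrestricted $k$, an $O(\log m\log k)$-approximation is known in quasi-polynomial time [10, 12].

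### 1.2 New results

Throughout, $|I|$ is the input length and $0<\varepsilon\le1/2$. We may assume that $1/\varepsilon$ is an integer. Path problems may be directed or undirected. All algorithms are deterministic.

**Theorem 1.** Minimum-norm $s$–$t$ path has a PTAS. More precisely, in time
$$(m/\varepsilon)^{O(\varepsilon^{-1}\log(1/\varepsilon))}\operatorname{poly}(|I|)$$
one can compute, without access to the norm, a list of $s$–$t$ paths with the following property. For every $s$–$t$ path $P$, the list contains a path $Q$ such that $f(v[Q])\le(1+\varepsilon)f(v[P])$ for all monotone symmetric norms $f$.

**Theorem 2.** Let the edges of a graph have nonnegative costs $c_1,\dots,c_k$ and nonnegative weights $w$, and let $B_1,\dots,B_k>0$. Call an $s$–$t$ path $P$ *admissible* if $c_i(P)\le B_i$ for all $i$. If an admissible path exists, then in time
$$(1/\varepsilon)^{O(k)}\operatorname{poly}(|I|)$$
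one can find an $s$–$t$ path $Q$ with $c_i(Q)\le(1+\varepsilon)B_i$ for all $i$, and with $w(Q)\le w(P)$ for every admissible $P$.

For fixed $\varepsilon$, this running time is polynomial whenever $k=O(\log m)$. Theorems 1 and 2 extend to general dynamic programs (Theorem 6 and Section 5).

**Theorem 3.** Minimum-norm perfect matching in bipartite graphs has a polynomial-time $O(\log\log m)$-approximation.

Two simple reductions complement Theorems 1 and 2.

**Proposition 4.** (a) Minimum-norm $s$–$t$ path has no FPTAS unless P = NP. (b) Under the Exponential Time Hypothesis, the time in Theorem 2 cannot be improved to $2^{o(k)}\operatorname{poly}(|I|)$, even for $\varepsilon=1/2$.

### 1.3 Ideas

We start from the key idea of Andoni, Nguyen, Nikolov, Razenshteyn and Waingarten [2], who used it for near neighbor search. Up to a factor $1+\varepsilon$, a symmetric norm on $\mathbb R^m$ is determined by a polynomial-size net of sorted dual vectors, each of which acts as a combination of top-$r$ norms. Rounding each level of such a vector separately gives $m^{O(\log\log m)}$ possibilities. A joint encoding of the levels gives $m^{O(1)}$.

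Section 2 uses such a net of level profiles to replace the norm by $O(\log m)$ budgets. Versions of this step appear in [4, 5].

Our main contribution is to use small dual nets *inside* the dynamic program. A table with $2^{O(k)}$ cells records a cost vector only coarsely, so errors accumulate over the levels of a recursion. A few linear functionals of the cost vector, however, can be recorded very accurately.

In the analysis, we replace the pieces of an optimal solution by stored pieces, one at a time. Each replacement must nearly preserve a functional that approximates the gradient of the error made so far. The errors then largely cancel, so the next level of the recursion can work with lower relative accuracy. The algorithm does not know the right functional and tries every one in a net. Since the required accuracy drops geometrically, the product of the net sizes over all levels is single-exponential in $k$.

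The cancellation argument is in the spirit of Blackwell approachability and of greedy proofs of the approximate Carathéodory theorem. The special treatment of coordinates with large error is inspired by partial coloring in discrepancy theory [11]. The tree splitting in Section 3 is a standard depth-reduction technique; compare [3].

## 2. From norms to budgets

For $x\ge0$, let $\operatorname{Top}_r(x)$ be the sum of the $r$ largest coordinates of $x$. We use the classical majorization theorem [7], in the form stated in [5]:

> If $x,y\ge0$ and $\operatorname{Top}_r(x)\le C\operatorname{Top}_r(y)$ for all $r$, then $f(x)\le Cf(y)$ for every monotone symmetric norm $f$.

For $\alpha\ge1$, an *$\alpha$-budget oracle* receives a set $U'\subseteq U$, nonnegative additive costs $c_i$, and budgets $B_i>0$. If some feasible subset of $U'$ meets all the budgets, the oracle returns a feasible $S\subseteq U'$ with $c_i(S)\le\alpha B_i$ for all $i$. Otherwise it returns any feasible set, or nothing.

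**Lemma 5.** Let $0<\delta\le1$, $\beta=1+\delta$ and $L=\lceil\log_\beta(2m/\delta)\rceil$. With at most $m4^L$ calls to an $\alpha$-budget oracle, each with $L$ budgets, one obtains a list with the following property. For every $S^*\in\mathcal F$, some $S$ in the list satisfies
$$f(v[S])\le(\alpha\beta^2+\delta)\,f(v[S^*])$$
for all monotone symmetric norms $f$.

*Proof.* Try each of the at most $m$ possibilities for $V=\max_{e\in S^*}v_e$, and put $U'=\{e:v_e\le V\}$. If $V=0$, any feasible subset of $U'$ suffices. Otherwise scale so that $V=1$.

For $1\le i\le L$, let $c_i(e)=1$ if $v_e>\beta^{-i}$, and let $c_i(e)=0$ otherwise. Then
$$1\le c_1(S^*)\le\dots\le c_L(S^*)\le m\le\beta^L.$$
Round $c_i(S^*)$ up to an integer power $B_i=\beta^{b_i}$. Since $0\le b_1\le\dots\le b_L\le L$, there are at most $\binom{2L}{L}\le4^L$ possible budget vectors, and we try them all. The correct one yields a set $S$ with $c_i(S)\le\alpha\beta\,c_i(S^*)$ for all $i$.

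Put $S'=\{e\in S:v_e>\beta^{-L}\}$ and $n_A(\tau)=|\{e\in A:v_e>\tau\}|$. For $0<\tau<1$, let $i\le L$ be least with $\beta^{-i}\le\tau$, or let $i=L$ if there is no such index. In both cases $\beta^{-i}\ge\tau/\beta$, and
$$n_{S'}(\tau)\le c_i(S)\le\alpha\beta\,n_{S^*}(\tau/\beta).$$
For $\tau\ge1$ we have $n_{S'}(\tau)=0$. The identity
$$\operatorname{Top}_r(v[A])=\int_0^\infty\min\{r,n_A(\tau)\}\,d\tau$$
now gives $\operatorname{Top}_r(v[S'])\le\alpha\beta^2\operatorname{Top}_r(v[S^*])$. The elements of $S\setminus S'$ add at most $m\beta^{-L}\le\delta\le\delta\operatorname{Top}_r(v[S^*])$. The majorization theorem completes the proof. ∎

## 3. Dynamic programs and their pieces

A *rule system* consists of a finite set of states and a finite set of rules. Each rule has the form $A\to()$, $A\to(B)$ or $A\to(B,C)$, where $A,B,C$ are states. A *derivation of $A$* is a finite ordered tree whose root is labeled by a rule with left side $A$, and whose child subtrees are derivations of the states on the right side of that rule. Its *size* is its number of nodes.

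Every rule $e$ has a cost vector $c(e)\in\mathbb Q_{\ge0}^k$ and a weight $w(e)\in\mathbb Q$. Any function on rules is extended to trees by summing over the nodes.

For paths, the states are the vertices. There is a rule $u\to(u')$ for each arc $uu'$, and a rule $t\to()$ of zero cost and weight. The derivations of $s$ are then the $s$–$t$ walks.

The following is our main technical result.

**Theorem 6.** Given a rule system and an integer $N\ge1$, one can compute in time $(1/\varepsilon)^{O(k)}\operatorname{poly}(N,|I|)$ a list of derivations with the following property. For every derivation $P$ of size at most $N$ with $\|c(P)\|_1\le k$, the list contains a derivation $Q$ of the same state and size such that
$$w(Q)\le w(P)\qquad\text{and}\qquad\|c(Q)-c(P)\|_\infty\le\varepsilon.$$

A *piece* is a partial derivation with between $1$ and $N$ nodes and at most two *holes*, that is, unfilled child positions. An *atom* is a piece with one node. The *type* of a piece consists of its root state, the left-to-right list of the states of its holes, and its size. There are $\operatorname{poly}(N,|I|)$ types. For paths, one can think of a piece as a walk, and of its type as its endpoints and length.

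A *composition* plugs one piece into a hole of another. It is allowed if the states match and the result is a piece. Whether it is allowed, and the type of the result, depend only on the two types and the chosen hole.

A *factorization* of $P$ is a binary expression tree with value $P$, whose internal nodes are compositions and whose leaves are pieces, called *factors*. Its *height* is the number of nodes on a longest root-to-leaf path. With at most $p$ factors, it has height at most $p$ and fewer than $2p$ nodes. Replacing factors by pieces of the same types gives a factorization of a piece with the type of $P$.

**Lemma 7.** Give the nodes of a piece $P$ nonnegative masses with total $\mu$, and let $q\ge1$ be an integer. Then $P$ has a factorization with at most $20q$ factors, each of which is an atom or has mass at most $\mu/q$.

Consequently, every piece has a factorization into atoms of height at most $1+40\lceil\log_2N\rceil$.

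*Proof.* While possible, choose a lowest node whose remaining subtree has mass greater than $\mu/q$, mark that node, and remove its subtree. At most $q$ nodes are marked. Every connected component of unmarked nodes of $P$ has mass at most $\mu/q$.

Also mark the at most two nodes that have a hole, and close the marked set under least common ancestors. At most $2(q+2)\le6q$ nodes are now marked. The factors are the marked nodes and the components of unmarked nodes. The root of each component is the root of $P$ or a child of a marked node, so there are at most $18q+1\le20q$ factors. Each component has at most one hole, because two marked nodes hanging directly below it would have their least common ancestor inside it.

Assemble $P$ from the bottom up. If two assembled subtrees must be plugged into the same factor, first plug in the one with fewer holes. The two subtrees have at most two holes in total, so the first has at most one. Hence every intermediate result is a piece.

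For the last assertion, apply the first one recursively with unit masses and $q=2$. ∎

## 4. Proof of Theorem 6

### 4.1 Parameters

Delete all rules with $\|c(e)\|_1>k$. Put $R_0=2/\varepsilon$ and $R_j=2$ for $j\ge1$. Define
$$M_0=kR_0,\qquad M_{j+1}=M_j/R_j,$$
so that $M_j=2^{1-j}k$ for $j\ge1$. Let $h=\lceil\log_2k\rceil+2$, which is the first index with $M_h\le1/2$. For $j<h$, put
$$a_j=2^{14}R_j^2,\qquad q_j=2R_ja_j,\qquad p_j=20q_j.$$
Finally, put
$$H_h=1+40\lceil\log_2N\rceil,\qquad H_j=H_{j+1}+p_j\ \ (j<h),$$
$$\theta=\frac1{8a_0M_0},\qquad\gamma=\frac{\theta}{H_0}.$$

For $u,u'\ge0$, write $u'\approx_d u$ if each of the two numbers is at most $(1+\gamma)^d$ times the other. This relation is preserved under sums. Since $(1+\gamma)^{H_0}\le e^\theta\le1+2\theta\le2$, for $d\le H_0$ we have
$$u'\approx_d u\quad\Longrightarrow\quad u'\le2u\ \text{ and }\ |u'-u|\le2\theta u.\tag{1}$$

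A *test* is a function from the rules to $\frac1N\mathbb Z_{\ge0}$. We write $\omega\circ x$ for the coordinatewise product of two vectors, and $\lambda^+,\lambda^-\ge0$ for the positive and negative parts of a vector $\lambda$.

### 4.2 The algorithm

The procedure $\mathrm{Rep}(j,c,\Lambda)$ receives a level $j\le h$, a cost function $c$ with values in $(\frac1N\mathbb Z_{\ge0})^k$, and a list $\Lambda$ of tests. The rules and their weights are the same in every call.

**Step 1: the mass test.** Let $\Lambda'$ consist of $\Lambda$ and the test $e\mapsto\|c(e)\|_1$. Since costs are nonnegative, the value of this test on a piece $Q$ is $\|c(Q)\|_1$.

**Step 2: generators.** Let $\mathcal G$ initially be the set of all atoms. If $j<h$, enumerate all $z\in\mathbb Z_{\ge0}^k$ and $\lambda\in\mathbb Z^k$ with
$$\|z\|_1\le8p_jM_j\qquad\text{and}\qquad\|\lambda\|_1\le8p_jM_j.$$
For each such pair, set $\omega=a_j\mathbf 1+z$ and add to $\mathcal G$ the output of
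$$\mathrm{Rep}\bigl(j+1,\ \omega\circ c,\ \Lambda'\cup\{\langle\lambda^+,c\rangle,\langle\lambda^-,c\rangle\}\bigr).$$

**Step 3: the table.** The *signature* of a piece $Q$ consists of:

* its type;
* the number $\lfloor\log_{1+\gamma}\ell(Q)\rfloor$ for each $\ell\in\Lambda'$, with a special symbol when $\ell(Q)=0$;
* if $j<h$, the integer vector $\lfloor8p_j\,c(Q)\rfloor$.

Process the sizes $1,\dots,N$ in increasing order. The candidates of a given size are the pieces of that size that belong to $\mathcal G$ or are compositions of two stored pieces. Discard the candidates with $\|c(Q)\|_1>2M_j$. Among the others, store one of minimum weight for each signature. Return all stored pieces.

The guarantee of the procedure is as follows.

**Proposition 8.** For every piece $P$ with $\|c(P)\|_1\le M_j$, the output of $\mathrm{Rep}(j,c,\Lambda)$ contains a piece $Q$ of the same type such that
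$$w(Q)\le w(P),\qquad\|c(Q)-c(P)\|_\infty\le1,\qquad\ell(Q)\approx_{H_j}\ell(P)\ \text{ for all }\ell\in\Lambda'.$$

### 4.3 The loss in the table

**Lemma 9.** Suppose that $\tilde P$ has a factorization with factors in $\mathcal G$, with $\nu$ nodes and height at most $d$. Suppose also that $(1+\gamma)^d\|c(\tilde P)\|_1\le2M_j$. Then some stored piece $Q$ of the same type satisfies $w(Q)\le w(\tilde P)$ and $\ell(Q)\approx_d\ell(\tilde P)$ for all $\ell\in\Lambda'$. If $j<h$, it also satisfies
$$\|c(Q)-c(\tilde P)\|_\infty\le\frac{\nu}{8p_j}.$$

*Proof.* We use induction on the factorization. If it is a single leaf, let $Q'=\tilde P$. Otherwise, its two subexpressions satisfy the hypothesis with $d-1$ in place of $d$. Let $Q'$ be the corresponding composition of their stored representatives.

In both cases, $Q'$ is a candidate with the type of $\tilde P$. It satisfies $w(Q')\le w(\tilde P)$ and $\ell(Q')\approx_{d-1}\ell(\tilde P)$ for all $\ell\in\Lambda'$. If $j<h$, its cost error is at most $(\nu-1)/(8p_j)$ in each coordinate. The mass test shows that $Q'$ is not discarded.

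Let $Q$ be the stored piece with the signature of $Q'$. Passing from $Q'$ to $Q$ does not increase the weight, and it changes each test by a factor of at most $1+\gamma$. If $j<h$, it changes each cost coordinate by at most $1/(8p_j)$. ∎

### 4.4 Proof of Proposition 8

We use downward induction on $j$.

For $j=h$, apply Lemma 9 to the factorization into atoms given by Lemma 7. This gives the claims about the weight and the tests. Both $c(P)$ and $c(Q)$ are nonnegative and have $\ell_1$-norm at most $2M_h\le1$. Hence $\|c(Q)-c(P)\|_\infty\le1$.

Now let $j<h$. Write $M,R,a,q,p$ for the parameters of level $j$, and put $x=c(P)$. Apply Lemma 7 with the node masses $\|c(e)\|_1$, obtaining a factorization with at most $p$ factors. Let $P_1,\dots,P_T$ be the factors that are not atoms, and put $x^t=c(P_t)$. Then
$$T\le p,\qquad\|x^t\|_1\le M/q,\qquad\sum_t x^t\le x.$$

We choose replacements $Q_1,\dots,Q_T\in\mathcal G$ in order. Define
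$$\delta^t=c(Q_t)-x^t,\qquad D^t=\sum_{u\le t}\delta^u,\qquad\Psi_t=\sum_{i=1}^k(1+x_i)(D_i^t)^2,$$
with $D^0=0$ and $\Psi_0=0$. We maintain three invariants:
$$\|\delta^u\|_1\le3\|x^u\|_1\quad\text{for all }u\le t,\tag{2}$$
$$\Psi_t\le\frac{11}{a}\sum_{u\le t}\|x^u\|_1+\frac{tM}{a^2},\tag{3}$$
$$\|D^t\|_\infty\le\frac34.\tag{4}$$
They hold for $t=0$. Suppose that they hold for $t-1$.

**Few coordinates have large error.** Since $p=40Ra$ and $51\cdot288\le2^{14}$, invariant (3) gives
$$\Psi_{t-1}\le\frac{(11+40R)M}{a}\le\frac{51M}{2^{14}R}\le\frac{M}{288R}.$$
Let $W_t=\{i:|D_i^{t-1}|>1/4\}$. Then
$$\sum_{i\in W_t}(1+x_i)\le16\Psi_{t-1}\le\frac{M}{18R}.\tag{5}$$

**Choice of the scaling.** Put $z_i=0$ for $i\notin W_t$. For $i\in W_t$, put
$$z_i=\min\{8p,\ \lceil8x_i/x_i^t\rceil\},$$
interpreted as $8p$ if $x_i^t=0$. By (5), $\|z\|_1\le8p|W_t|\le8pM$. Moreover, $z_ix_i^t\le8x_i+x_i^t\le9x_i$. With $\omega=a\mathbf 1+z$, a second use of (5) gives
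$$\|\omega\circ x^t\|_1\le\frac{aM}{q}+9\sum_{i\in W_t}x_i\le\frac{M}{2R}+\frac{M}{2R}=M_{j+1}.\tag{6}$$

**Choice of the dual vector.** Put $g_i=(1+x_i)D_i^{t-1}$. By (2) and (4),
$$\|g\|_1\le\|D^{t-1}\|_1+\|x\|_1\|D^{t-1}\|_\infty\le4M.$$
Obtain $\lambda\in\mathbb Z^k$ by rounding each coordinate of $ag$ toward zero. Then
$$\|\lambda\|_1\le4aM\le8pM\qquad\text{and}\qquad\|g-\lambda/a\|_\infty\le1/a.$$

**The replacement.** The pair $(z,\lambda)$ is enumerated in Step 2. By (6), Proposition 8 at level $j+1$ applies to $P_t$ in the corresponding call. It supplies a piece $Q_t\in\mathcal G$ with the type of $P_t$ such that $w(Q_t)\le w(P_t)$ and
$$|\delta_i^t|\le\frac1{a+z_i}\le\frac1a\quad\text{for all }i.\tag{7}$$
It also gives $\ell(Q_t)\approx_{H_{j+1}}\ell(P_t)$ for all $\ell\in\Lambda'$ and for the two tests $\langle\lambda^\pm,c\rangle$.

**Proof of (2).** The mass test and (1) give $\|c(Q_t)\|_1\le2\|x^t\|_1$. Therefore $\|\delta^t\|_1\le3\|x^t\|_1$.

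**Proof of (3).** Apply (1) to the two tests $\langle\lambda^\pm,c\rangle$. Since $\theta\le1/(8aM)$,
$$|\langle\lambda,\delta^t\rangle|\le2\theta\,\langle\lambda^++\lambda^-,x^t\rangle\le8\theta aM\|x^t\|_1\le\|x^t\|_1.$$
Consequently,
$$\langle g,\delta^t\rangle\le\frac{|\langle\lambda,\delta^t\rangle|+\|\delta^t\|_1}{a}\le\frac{4\|x^t\|_1}{a}.$$
Together with (2) and (7), this gives
$$\begin{aligned}\Psi_t-\Psi_{t-1}&=2\langle g,\delta^t\rangle+\sum_i(\delta_i^t)^2+\sum_ix_i(\delta_i^t)^2\\&\le\frac{8\|x^t\|_1}{a}+\frac{3\|x^t\|_1}{a}+\frac{M}{a^2},\end{aligned}$$
which proves (3).

**Proof of (4).** Fix $i$, and let $t_0\le t$ be the last step with $i\notin W_{t_0}$. Such a step exists because $W_1=\emptyset$. Then $|D_i^{t_0}|\le1/4+1/a\le1/2$.

For $t_0<u\le t$ we have $i\in W_u$. By (7) and the choice of $z$ at step $u$,
$$|\delta_i^u|\le\frac1{8p}+\frac{x_i^u}{8x_i},$$
where $0/0$ is read as $0$. These bounds sum to at most $1/8+1/8$. Hence $|D_i^t|\le3/4$.

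**Conclusion.** Replace every $P_t$ by $Q_t$ in the factorization, keep the atomic factors, and call the result $\tilde P$. All its factors belong to $\mathcal G$, it has the type of $P$, and
$$w(\tilde P)\le w(P),\qquad\|c(\tilde P)-x\|_\infty\le\frac34,\qquad\ell(\tilde P)\approx_{H_{j+1}}\ell(P)\ \ (\ell\in\Lambda').$$
In particular, $(1+\gamma)^p\|c(\tilde P)\|_1\le(1+\gamma)^{H_j}M\le2M$.

Lemma 9 therefore applies with $d=p$ and $\nu<2p$. It gives a stored piece $Q$ with $w(Q)\le w(P)$, with $\|c(Q)-x\|_\infty\le3/4+1/4$, and with $\ell(Q)\approx_{H_j}\ell(P)$ for all $\ell\in\Lambda'$. This proves Proposition 8. ∎

### 4.5 The initial call

For the original cost function $c$, define $\hat c(e)=\lfloor NR_0c(e)\rfloor/N$. Run $\mathrm{Rep}(0,\hat c,\emptyset)$ and output the returned pieces that have no holes.

For every piece $P$, each coordinate of $R_0c(P)-\hat c(P)$ lies in $[0,1]$. If $\|c(P)\|_1\le k$, then $\|\hat c(P)\|_1\le M_0$. Proposition 8 then supplies a piece $Q$ of the same type with $w(Q)\le w(P)$ and
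$$\|c(Q)-c(P)\|_\infty\le\frac{\|\hat c(Q)-\hat c(P)\|_\infty+1}{R_0}\le\varepsilon.$$
So the output has the property claimed in Theorem 6.

### 4.6 Running time

For $j<h$, let $\sigma_j=\lceil16p_jM_j\rceil$, and let $Z_j$ be the number of vectors in $\mathbb Z^k$ with $\ell_1$-norm at most $\sigma_j$. Splitting vectors into positive and negative parts gives $Z_j\le\binom{2k+\sigma_j}{2k}$.

Since $\sigma_0=O(k/\varepsilon^4)$,
$$Z_0\le\Bigl(e\bigl(1+\tfrac{\sigma_0}{2k}\bigr)\Bigr)^{2k}=(1/\varepsilon)^{O(k)}.$$
For $1\le j<h$ we have $\sigma_j=O(2^{-j}k)$. By Vandermonde's identity,
$$Z_j\le\sum_i\binom{2k}{i}\binom{\sigma_j}{i}\le\sum_i\frac{(2k\sigma_j)^i}{(i!)^2}\le e^{2\sqrt{2k\sigma_j}}=e^{O(2^{-j/2}k)}.$$
The exponents form a geometric series, so $\prod_{j<h}Z_j=(1/\varepsilon)^{O(k)}$. A call at level $j<h$ makes at most $Z_j^2$ recursive calls. The total number of calls is therefore $(1/\varepsilon)^{O(k)}$.

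It remains to count the signatures in one call. There are polynomially many types. For $j<h$, the vector $\lfloor8p_jc(Q)\rfloor$ of a stored piece has $\ell_1$-norm at most $\sigma_j$, so it takes at most $Z_j$ values.

Each call has at most $3h+1$ tests. The entries of every $\omega$ and $\lambda$ are at most $(k/\varepsilon)^{O(1)}$ in absolute value. Hence every nonzero test value of a piece lies between $1/N$ and $N(k/\varepsilon)^{O(h)}$. Also $1/\gamma\le(k\log(2N)/\varepsilon)^{O(1)}$, with logarithms to base 2. Each test thus contributes $(k\log(2N)/\varepsilon)^{O(1)}$ possibilities, and all tests together contribute at most
$$\bigl(k\log(2N)/\varepsilon\bigr)^{O(\log2k)}\le(1/\varepsilon)^{O(k)}N^{O(1)}.$$
Here we used
$$\log(2k)\,\log\log(2N)\le(\log2k)^2+(\log\log2N)^2=O(k+\log N).$$

Every table therefore has size $(1/\varepsilon)^{O(k)}\operatorname{poly}(N,|I|)$. A call processes the outputs of its recursive calls and at most two compositions for each ordered pair of stored pieces. Each signature can be computed exactly in time $\operatorname{poly}(N,|I|,1/\varepsilon)$. This proves Theorem 6. ∎

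## 5. Paths and other dynamic programs

**Proof of Theorem 2.** Divide each $c_i$ by $B_i$. Use the rule system for walks, with $N$ equal to the number of vertices. Every admissible path is a derivation of size at most $N$ with $\|c(P)\|_1\le k$.

Apply Theorem 6. Among the listed $s$–$t$ walks whose costs are all at most $1+\varepsilon$, choose one of minimum weight. Its weight is at most that of every admissible path. Removing its cycles increases neither a cost nor the weight. ∎

**Proof of Theorem 1.** Put $\delta=\varepsilon/8$. Theorem 2 provides a $(1+\delta)$-budget oracle. Lemma 5 then gives the ratio $(1+\delta)^3+\delta\le1+\varepsilon$.

Since $L=O(\varepsilon^{-1}\log(m/\varepsilon))$, the running time $m4^L(1/\delta)^{O(L)}\operatorname{poly}(|I|)$ is as claimed. To obtain the PTAS, evaluate $f$ on the list and return the best path. ∎

**Other problems.** Suppose that the rules of a polynomial-size system are labeled by sets of elements of $U$. The *yield* of a derivation is the multiset union of its labels. Assume that, for a fixed start state and a polynomial bound $N$:

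* every inclusion-minimal feasible set is the yield of a derivation of size at most $N$;
* from any derivation of size at most $N$, a feasible subset of its yield can be found in polynomial time.

Give each rule the total cost of its label, and delete the rules that use elements outside $U'$. The proof of Theorem 2 then gives a $(1+\delta)$-budget oracle, so the minimum-norm problem has a PTAS.

One example is interval cover, for which [5] gives a constant ratio. Another is Steiner tree with $O(\log m)$ terminals, through the Dreyfus–Wagner recurrence [6].

## 6. Bipartite perfect matching

**Lemma 10.** Suppose that a bipartite graph with costs $c(e)\in\mathbb Q_{\ge0}^k$ has a perfect matching $F^*$ with $c(F^*)\le\mathbf 1$. Then in time $2^{O(k)}\operatorname{poly}(|I|)$ one can find a perfect matching all of whose costs are $O(\log2k)$.

*Proof.* We first find a cheap matching that misses few vertices, and then augment it.

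**A nearly perfect matching.** Compute a vertex $x$ of the polytope of fractional perfect matchings with $\sum_ex_ec(e)\le\mathbf 1$. Keep the edges with $x_e=1$, and let $H$ be the graph formed by the edges with $0<x_e<1$.

The graph $H$ has minimum degree at least two. Also $|E(H)|\le|V(H)|+k$, since otherwise some nonzero perturbation supported on $H$ would preserve all degrees and costs. Hence $\sum_u(\deg_Hu-2)\le2k$, and at most $6k$ edges meet vertices of degree at least three. Delete those edges. What remains consists of paths and even cycles.

Give each edge the mass $x_e\|c(e)\|_1$. The total mass is at most $k$. Delete one edge from each cycle of mass greater than $1/k$. Then scan each path, and whenever the accumulated mass exceeds $1/k$, delete the current edge and reset the sum. Each of these two steps deletes at most $k^2$ edges. Every remaining component has mass at most $1/k$.

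On each component $C$, the vector $x$ is a convex combination of the two alternating matchings $A_C$ and $B_C$, one of which may be empty. So at least one of them has a cost vector of $\ell_1$-norm at most $1/k$.

Consider all ways to choose one convex coefficient per component without changing the total cost vector. They form a cube cut by $k$ equations, so a vertex of this polytope has at most $k$ fractional coefficients. Compute such a vertex. On a component with an integral coefficient, take the indicated matching. On any other component, take whichever of $A_C,B_C$ has the smaller $\ell_1$-cost.

Together with the edges kept at the start, this gives a matching whose costs are all at most $1+k\cdot(1/k)=2$. Every exposed vertex is an endpoint of a deleted edge. So there are $r_0\le6k+2k^2\le8k^2$ exposed vertices on each side.

**Augmentation.** Maintain a vector $y\in\mathbb Q_{>0}^k$, initially $\mathbf 1$. Suppose that the current matching $F$ has $r\ge1$ exposed vertices on each side.

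Form the usual residual digraph, with a source joined to the exposed left vertices and a sink joined from the exposed right vertices. Edges outside $F$ keep their costs, and all other arcs have cost zero. The set $F\triangle F^*$ contains $r$ disjoint augmenting paths, whose cost vectors sum to at most $\mathbf 1$. One of them therefore has a cost vector $b^*\le\mathbf 1$ with $\langle y,b^*\rangle\le\|y\|_1/r$.

Apply Theorem 2 with unit budgets, $\varepsilon=1/2$ and $w=\langle y,c\rangle$. It finds an augmenting path whose cost vector $b$ satisfies $b\le\frac32\mathbf 1$ and $\langle y,b\rangle\le\|y\|_1/r$. Augment along this path, and replace each $y_i$ by $y_i(1+b_i)$.

This multiplies $\|y\|_1$ by at most $1+1/r$. When the matching is perfect, we have
$$\|y\|_1\le k\prod_{r=1}^{r_0}(1+1/r)=k(r_0+1).$$
Since $1+u\ge e^{u/2}$ for $0\le u\le2$, the augmentations add at most $2\ln(k(r_0+1))=O(\log2k)$ to each cost. ∎

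**Proof of Theorem 3.** Apply Lemma 5 with $\delta=1$, so that $L=O(\log m)$. After scaling the budgets to one, Lemma 10 is a polynomial-time budget oracle with $\alpha=O(\log2L)=O(\log\log m)$. ∎

## 7. Proof of Proposition 4

**(a)** We reduce from Exact Cover by 3-Sets on $\{1,\dots,n\}$. We may assume that $3$ divides $n$ and that every element occurs in some triple.

The *block* of element $i$ is a path with one edge of value $i+1$ and $(n+1)^2-(i+1)^2$ edges of value 1. The squares of the values in any block sum to $(n+1)^2$. The graph consists of $n/3$ stages in series. Each stage has one parallel route for every triple, formed by concatenating the blocks of its three elements.

Let $y\in\mathbb R^m$ list the values of one block per element, in nonincreasing order and padded with zeros. Define the monotone symmetric norm
$$f(x)=\max_r\frac{\operatorname{Top}_r(|x|)}{\operatorname{Top}_r(y)}.$$
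An exact cover gives a path of norm 1.

Conversely, let $x$ be the sorted value vector of an $s$–$t$ path with $f(x)\le1$, and put $x_{m+1}=0$. Summation by parts gives
$$\langle x,y-x\rangle=\sum_r(x_r-x_{r+1})\bigl(\operatorname{Top}_r(y)-\operatorname{Top}_r(x)\bigr)\ge0.$$
The path contains exactly $n$ blocks, so
$$0=\|y\|_2^2-\|x\|_2^2=\|y-x\|_2^2+2\langle x,y-x\rangle.$$
Thus $x=y$. Each value $i+1$ then occurs exactly once, so the chosen triples form an exact cover.

If there is no exact cover, integrality shows that every path has norm at least $1+1/\|y\|_1$. Since $\|y\|_1\le n(n+1)^2$, an FPTAS would distinguish the two cases in polynomial time.

**(b)** Given a 3-CNF formula, build a series of bundles of parallel edges. A path chooses a truth value for each variable, and then one literal from each clause.

Introduce one budget, equal to 1, for each occurrence of a literal. It is charged 1 if the truth assignment falsifies the literal, and 1 if the clause chooses that occurrence. If the formula is satisfiable, some path meets all the budgets. Otherwise every path has some cost equal to 2.

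The number $k$ of budgets is at most three times the number of clauses. By [9], the Exponential Time Hypothesis excludes 3-SAT algorithms that are subexponential in the number of clauses. ∎

## 8. Remaining questions

Theorem 1 and Proposition 4(a) show that minimum-norm $s$–$t$ path has a PTAS but, unless P = NP, no FPTAS. The constants in our exponents are very large, and we have not optimized them. For perfect matching we do not obtain a constant ratio, and our argument does not cover nonbipartite graphs.
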